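\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoremprime}{Theorem 1$'$}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tl}{\tilde\ell}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\exc}{exc}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\re}{Re}

\title{Sharp Restriction Estimates for the Paraboloid in $\F_p^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the restriction conjecture of Mockenhaupt and Tao for the paraboloid in $\F_p^3$, for every odd prime $p$ and with no loss at the endpoint. The extension operator maps $L^2$ to $\ell^3$ if $-1$ is not a square, and it maps $L^3$ to $\ell^3$ if $-1$ is a square.
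\end{abstract}

\section{Introduction}

\paragraph{Kakeya and restriction problems in finite fields.}
The polynomial method has settled the finite field Kakeya problem. Dvir \cite{dvir} showed that the density of a subset of $\F_q^n$ containing a line in every direction is bounded below in terms of $n$ alone. Dvir, Kopparty, Saraf and Sudan \cite{dkss} improved the bound by means of polynomials that vanish to high order, and Bukh and Chao \cite{bc} reached the asymptotically sharp density $2^{-n+1}$. Much less is known about the oscillatory counterpart of this problem, the restriction problem of Mockenhaupt and Tao \cite{mt}.

Let $p$ be an odd prime, and put $e(a)=\exp(2\pi i a/p)$. The \emph{extension operator} of the paraboloid in $\F_p^3$ takes $f\colon\F_p^2\to\C$ to
\[
  Ef(x,t)=\frac1{p^2}\sum_{\xi\in\F_p^2}f(\xi)\,e(x\cdot\xi+t\,\xi\cdot\xi),\qquad (x,t)\in\F_p^2\times\F_p .
\]
We write $\E$ for averages and $\|f\|_s=(\E|f|^s)^{1/s}$, whereas $\ell^r$ refers to the counting measure. The notation $a\lesssim b$ means $a\le Cb$ for an absolute constant $C$. The problem is to find the exponents for which, uniformly in $p$,
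\begin{equation}\label{eq:ext}
  \|Ef\|_{\ell^r}\lesssim\|f\|_s .
\end{equation}
Constant functions and point masses show that \eqref{eq:ext} requires $r\ge3$ and $r\ge\frac32s'$, where $s'$ is the conjugate exponent. If $-1$ is a square, the paraboloid contains lines, and these force $r\ge 2s'$. The restriction conjecture says that there are no other obstructions.

The Stein--Tomas argument gives $(s,r)=(2,4)$. When $-1$ is not a square, Mockenhaupt and Tao obtained $s=2$ and $r>18/5$. For prime fields, a series of improvements based on incidence geometry began with \cite{lewko_new} and led to $r>176/51$ in \cite{lewko_bil}. The current record, $r>10/3$, is due to Lewko \cite{lewko_st} and to Miao and Xie \cite{mx}, who derived it from their sharp Szemer\'edi--Trotter theorem for $\F_p^2$. When $-1$ is a square, Lewko \cite{lewko_kak} showed that the conjecture implies Dvir's theorem, and went below $r=4$ using the Kakeya maximal estimate of Ellenberg, Oberlin and Tao \cite{eot}.

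\paragraph{Our result.}
We prove the conjecture in both cases.

\begin{theorem}\label{thm:main}
For every odd prime $p$ and every $f\colon\F_p^2\to\C$,
\[
  \|Ef\|_{\ell^3}\lesssim
  \begin{cases}
    \|f\|_2&\text{if $-1$ is not a square in $\F_p$},\\
    \|f\|_3&\text{if $-1$ is a square in $\F_p$}.
  \end{cases}
\]
\end{theorem}

Interpolation with the trivial bound $\|Ef\|_{\ell^\infty}\le\|f\|_1$ then gives \eqref{eq:ext} in the whole conjectured range.

Our starting point is a lesson of \cite{bc}, also exploited by Chao and Yu \cite{cy}: the dimension count in the method of multiplicities can be asymptotically exact. We observe that an exact count detects cancellation. If the prescribed multiplicities are multiplied by $1+\eps g$, where $g$ has mean zero, then the required degree changes only by a term of order $\eps^2$, whereas the total multiplicity on a line changes by a term of order $\eps$.

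\paragraph{Paper organization.}
Section~\ref{sec:split} treats the case in which $-1$ is a square, where ordinary polynomials suffice. In Section~\ref{sec:nonsplit} we handle the other case by running the same argument on a ruled threefold. Section~\ref{sec:problems} discusses sharpness and the cases that remain open.

\section{Simple argument when $-1$ is a square}\label{sec:split}

For $F\colon\F_p^2\to\C$, define its Fourier coefficients on lines and on the whole plane by
\[
  TF(a,t,y)=\E_{\xi}\,F(\xi,a+t\xi)\,e(y\xi),\qquad
  \widehat F(\alpha,\beta)=\E_{\xi,u}\,F(\xi,u)\,e(\alpha\xi+\beta u).
\]
The heart of this section is the following bound.

\begin{theorem}\label{thm:lines}
Let $\eps>0$. If $\|F\|_2\le1$ and $\|F\|_\infty\le1/\eps$, then
\[
  \#\{|TF|\ge8\eps\}\lesssim p\,\eps^{-4}+p^2\,\#\{|\widehat F|\ge2\eps\}.
\]
\end{theorem}

We shall repeatedly use a consequence of Plancherel's identity: for any $h\colon\F_p^n\to\C$,
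\begin{equation}\label{eq:var}
  \sum_{\Pi}|\E_\Pi h-\E h|^2\le p\,\E|h|^2,
\end{equation}
where $\Pi$ ranges over the affine hyperplanes.

\paragraph{Deduction of Theorem~\ref{thm:main} when $-1$ is a square.}
After a linear change of variables, the extension of $f$ is $p^{-2}\sum_{\xi,\eta\in\F_p} f(\xi,\eta)e(a\eta+y\xi+t\xi\eta)$. As in \cite{lewko_kak}, we take the Fourier transform in one variable, and set
\[
  F(\xi,u)=p^{-1/2}\sum_\eta f(\xi,\eta)e(u\eta).
\]
Then $Ef=p^{-1/2}TF$ and $\widehat F(\alpha,\beta)=p^{-1/2}\E_\xi f(\xi,-\beta)e(\alpha\xi)$. Normalize $\|f\|_3=1$. Plancherel's identity in one variable, together with $\|\cdot\|_{\ell^3}\le\|\cdot\|_{\ell^2}$ and H\"older's inequality, gives
\begin{equation}\label{eq:packets}
  \|F\|_2\le1,\qquad \sum|F|^3\le p^{5/2},\qquad \sum|\widehat F|^3\le p^{-1/2}.
\end{equation}
Our task is to show that $\sum|TF|^3\lesssim p^{3/2}$.

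For $j\in\mathbb Z$, let $M_j=\{2^j\le|F|<2^{j+1}\}$ and $F_j=F1_{M_j}$. Note that $|M_j|\le4^{-j}p^2$. Let $\ell$ denote the line $u=a+t\xi$, and let $N_j(\ell)=|\ell\cap M_j|$. Call $\ell$ \emph{$j$-rich} if $N_j(\ell)\ge\max(2,2|M_j|/p)$. Counting pairs of points, and using \eqref{eq:var}, we get
\[
  \sum_{\ell\ j\text{-rich}}N_j(\ell)^2\le\min\bigl(2|M_j|^2,\,4p|M_j|\bigr).
\]
For each line we have $\sum_y|TF_j|^3\le\E_\ell|F_j|\cdot\E_\ell|F_j|^2\le8^{j+1}N_j(\ell)^2/p^2$. Hence
\[
  \sum_{\ell\ j\text{-rich}}\ \sum_y|TF_j|^3\lesssim\min(2^{-j}p^2,\,2^jp).
\]
The cube roots of the right side sum to $O(p^{1/2})$. So, by the triangle inequality and \eqref{eq:packets}, the function
\[
  R(a,t,y)=\frac4p\max_\ell|F|+\sum_{j:\ \ell\text{ is $j$-rich}}|TF_j(a,t,y)|
\]
satisfies $\sum R^3\lesssim p^{-1}\sum|F|^3+p^{3/2}\lesssim p^{3/2}$.

Now let $\eps=2^{-i}$ and $F'=\sum_{j<i}F_j$. Then $\|F'\|_\infty\le1/\eps$ and $\E|F-F'|\le\eps$. In particular, $|\widehat F-\widehat{F'}|\le\eps$. If $\ell$ is not $j$-rich, then $|TF_j|\le p^{-1}\max_\ell|F_j|+4\E|F_j|$. Summing over $j\ge i$ gives $|TF|\le|TF'|+4\eps+R$. Theorem~\ref{thm:lines}, applied to $F'$, now yields
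\[
  \#\{|TF|\ge13\eps\}\lesssim p\,\eps^{-4}+p^2\,\#\{|\widehat F|\ge\eps\}+\#\{R\ge\eps\}.
\]
We multiply by $\eps^3$ and sum over the dyadic $\eps\ge p^{-1/2}$. The points at which $|TF|\lesssim p^{-1/2}$ contribute $O(p^{3/2})$ to $\sum|TF|^3$. Therefore
\[
  \sum|TF|^3\lesssim p^{3/2}+p^2\sum|\widehat F|^3+\sum R^3\lesssim p^{3/2}.
\]

\paragraph{Multiplicities along lines.}
From here on all geometry takes place over the algebraic closure $\overline\F_p$. A point, line or plane is \emph{rational} if it is defined over $\F_p$. For a non-zero polynomial $P$, let $\mult(P,x)$ be its order of vanishing at a point $x$, and let $\mult(P,\ell)$ be its order of vanishing at a general point of a line $\ell$. The Schwartz--Zippel lemma with multiplicities \cite{dkss} states that, for $P$ in $n$ variables,
\begin{equation}\label{eq:sz}
  \sum_{x\in\F_p^n}\mult(P,x)\le p^{n-1}\deg P .
\end{equation}
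We work in $3$-space with coordinates $(\xi,u,z)$, and write $\tau$ for the translation $z\mapsto z+1$. Let $\cL$ consist of the rational lines
\[
  \ell(a,t,y,z_0)=\{(\xi,\,a+t\xi,\,z_0+y\xi)\}.
\]
The orbits of $\tau$ on $\cL$ are indexed by the triples $(a,t,y)$. The \emph{excess} of $P$ on $\ell\in\cL$ is
\[
  \exc(P,\ell)=\sum_{x\in\ell\cap\F_p^3}\mult(P,x)-\deg P .
\]
The excess of a product is the sum of the excesses of the factors.

\begin{lemma}\label{lem:excess}
Let $\ell\in\cL$.
\begin{enumerate}
\item[(a)] For every $P\ne0$ we have $\exc(P,\ell)\le p\mult(P,\ell)$.
\item[(b)] If $P$ is irreducible of degree at least $2$, and $\tau$ fixes the surface $P=0$, then $\exc(P,\ell)\le0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Make $\ell$ the first coordinate axis, and write $P=\sum c_{ij}(x_1)x_2^ix_3^j$. Put $m=\mult(P,\ell)$. Some $c_{ij}$ with $i+j=m$ is non-zero. It has degree at most $\deg P$, and it vanishes at each $x\in\ell$ to order at least $\mult(P,x)-m$.

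(b) The $p$ translates of $\ell$ partition the rational points of the plane $u=a+t\xi$, and they all carry the same total multiplicity. The restriction of $P$ to this plane is non-zero, and restriction does not decrease multiplicities. It remains to apply \eqref{eq:sz} with $n=2$.
\end{proof}

\begin{lemma}\label{lem:light}
If every irreducible factor of $P$ occurs with exponent at most $\kappa$, then at most $(\deg P)^2/(2\kappa^2)$ lines $\ell\in\cL$ satisfy $\mult(P,\ell)\ge2\kappa$.
\end{lemma}
\begin{proof}
B\'ezout's theorem in a general plane shows that $\sum_\ell\mult(Q,\ell)\mult(Q',\ell)\le\deg Q\deg Q'$ for coprime $Q,Q'$. Write $P=\prod P_j^{\mu_j}$ with distinct irreducible $P_j$, and put $m_j=\mult(P_j,\ell)$ and $m=\sum\mu_jm_j$. Since $P_j$ is not a $p$-th power, it has a non-zero partial derivative. This derivative is coprime to $P_j$, so $\sum_\ell m_j(m_j-1)\le(\deg P_j)^2$. Consequently,
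\[
  \sum_\ell m(m-\kappa)\le\sum_\ell\Bigl(\sum_{j\ne j'}\mu_j\mu_{j'}m_jm_{j'}+\sum_j\mu_j^2m_j(m_j-1)\Bigr)\le(\deg P)^2,
\]
where we may sum over any subset of $\cL$. Each line with $m\ge2\kappa$ contributes at least $2\kappa^2$.
\end{proof}

The next lemma is the flat point argument of Guth and Katz \cite{gk}, which Ellenberg and Hablicsek \cite{eh} adapted to positive characteristic.

\begin{lemma}\label{lem:flat}
An irreducible surface $P=0$ of degree $2\le\delta\le p/6$ contains at most $5p\delta$ rational lines.
\end{lemma}
\begin{proof}
Let $\Phi_{ij}=(\nabla P\times e_i)^{\mathsf T}(\nabla^2P)(\nabla P\times e_j)$ for $1\le i,j\le 3$. These polynomials have degree less than $3\delta$. They all vanish at a point of the surface exactly when the point is singular or the Hessian form is zero on the tangent plane. In particular, they vanish wherever three lines of the surface meet.

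Suppose that $P$ divides every $\Phi_{ij}$. Near a smooth point, write the surface as the graph of a formal power series $h(x_1,x_2)$. Differentiating $P(x_1,x_2,h)=0$ twice shows that all second partial derivatives of $h$ are zero. So $h$ has no terms of degrees $2,\dots,p-1$, and the restriction of $P$ to the tangent plane vanishes to order at least $p>\delta$. The tangent plane then lies in the surface, which is impossible.

Thus some $\Phi=\Phi_{ij}$ is coprime to $P$. At most $3\delta^2\le p\delta$ lines lie in $\{P=\Phi=0\}$. Any other rational line of the surface contains at least $p-3\delta\ge p/2$ rational points at which $\Phi\neq0$, and each such point is on at most two lines of the surface. By \eqref{eq:sz} there are at most $\delta p^2$ rational points, and hence at most $4p\delta$ such lines.
\end{proof}

Surfaces of larger degree can contain many more lines. We deal with them by comparing them with their translates. The lemma is stated so that it also applies in Section~\ref{sec:nonsplit}.

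\begin{lemma}\label{lem:translate}
Let $\tau$ be an automorphism of order $p$ of a threefold, and consider a finite family of curves made up of $\tau$-orbits of size $p$. Let $\cW$ be a set of at most $p/16$ irreducible surfaces, none of which is fixed by $\tau$. Suppose that the numbers $I(W,W')\ge0$, for $W,W'\in\cW$, are such that $\tau^cW\cap W'$ contains at most $I(W,W')$ of the curves whenever $\tau^cW\ne W'$. Then the number of orbits having at least $p/8$ curves that lie on members of $\cW$ is at most
\[
  \frac{128}{p}\sum_{W,W'\in\cW}I(W,W').
\]
\end{lemma}
\begin{proof}
For each curve $\ell$ that lies on a member of $\cW$, choose such a member $W_\ell$. Call a pair $(\ell,\ell')$ of these curves \emph{good} if $\ell'=\tau^c\ell$ and $\tau^cW_\ell\ne W_{\ell'}$ for some $c\in\F_p$. As $p$ is prime, the surfaces $\tau^cW_\ell$ with $c\in\F_p$ are distinct, so at most $p/16$ of them belong to $\cW$. Every orbit that we are counting therefore contains at least $\frac p8\cdot\frac p{16}$ good pairs. On the other hand, a good pair is determined by $c$, $W_\ell$, $W_{\ell'}$ and the curve $\ell'\subset\tau^cW_\ell\cap W_{\ell'}$. So there are at most $p\sum I(W,W')$ good pairs.
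\end{proof}

\paragraph{Proof of Theorem~\ref{thm:lines}.}
There are only $p^3$ triples $(a,t,y)$, and $|TF|\le1/\eps$. We may thus assume that $C_0p^{-1/2}\le\eps\le1$ for a large constant $C_0$. In particular, $p$ is large. Put
\[
  g(\xi,u,z)=\re\bigl(F(\xi,u)e(z)\bigr).
\]
Then $\E g=0$, $\E g^2\le\frac12$ and $|g|\le1/\eps$. The average of $g$ over $\ell(a,t,y,z_0)$ is $\re\bigl(e(z_0)TF(a,t,y)\bigr)$. Its average over the rational plane $z=\alpha\xi+\beta u+\gamma$ is $\re\bigl(e(\gamma)\widehat F(\alpha,\beta)\bigr)$, and this plane can contain $\ell(a,t,y,z_0)$ only if $y=\alpha+\beta t$. On planes parallel to the $z$-axis the average is zero.

For each $(\alpha,\beta)$ with $|\widehat F(\alpha,\beta)|\ge2\eps$, discard the $p^2$ triples with $y=\alpha+\beta t$. Let $\mathcal B$ be the set of remaining triples at which $|TF|\ge8\eps$. We must show that $|\mathcal B|\lesssim p\eps^{-4}$. Call a line \emph{biased} if its orbit is indexed by an element of $\mathcal B$ and $\E_\ell g\ge4\eps$. Each such orbit contains at least $p/4$ biased lines. Moreover, $\E_\Pi g<2\eps$ for every rational plane $\Pi$ that contains a biased line.

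The function $1+\eps g$ is non-negative, and
\[
  \E(1+\eps g)^3=1+3\eps^2\E g^2+\eps^3\E g^3\le1+2\eps^2<(1+\eps^2)^3 .
\]
Let $n\to\infty$. Vanishing to order at least $n(1+\eps g(x))$ at every $x\in\F_p^3$ imposes at most $\frac16n^3p^3\,\E(1+\eps g)^3+O_p(n^2)$ linear conditions. The polynomials of degree at most $(1+\eps^2)np$ form a space of dimension $\frac16n^3p^3(1+\eps^2)^3+O_p(n^2)$. So for large $n$ some non-zero $P$ of this degree satisfies all the conditions. Setting $\kappa=n\eps^2$, we have
\[
  \deg P\le2np,\qquad\text{and}\qquad\exc(P,\ell)\ge3p\kappa\quad\text{for every biased }\ell .
\]

Call an irreducible factor of $P$ \emph{heavy} if its exponent exceeds $\kappa$. The degrees of the distinct heavy factors add up to at most $2p\eps^{-2}$. Let $P_0$ be what is left of $P$ once the heavy factors are removed. By Lemma~\ref{lem:light}, all but $2p^2\eps^{-4}$ biased lines satisfy $\mult(P_0,\ell)<2\kappa$. For these lines Lemma~\ref{lem:excess}(a) gives $\exc(P_0,\ell)<2p\kappa$, so some heavy factor has positive excess on $\ell$. Assign $\ell$ to such a factor. By Lemma~\ref{lem:excess}(a) again, $\ell$ lies on the corresponding surface. There are three kinds of factors.

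\emph{Planes.} A plane that is not rational contains at most one rational line. By \eqref{eq:var}, a rational plane $\Pi$ contains at most $p\eps^{-2}\E_\Pi g^2$ biased lines. There are $N\le2p\eps^{-2}$ heavy planes. Applying \eqref{eq:var} to $g^2$, and then the Cauchy--Schwarz inequality, we bound the sum over the rational ones by
\[
  \sum_\Pi\E_\Pi g^2\le N+(Np\,\E g^4)^{1/2}\lesssim p\eps^{-2}.
\]
Hence $O(p^2\eps^{-4})$ lines are assigned to planes.

\emph{Degrees from $2$ to $p/6$.} By Lemma~\ref{lem:flat}, at most $10p^2\eps^{-2}$ lines are assigned to these factors.

\emph{Degrees above $p/6$.} Let $\cW$ be the set of these surfaces to which some line is assigned. Then $|\cW|\le12\eps^{-2}\le p/16$, and by Lemma~\ref{lem:excess}(b) none of them is fixed by $\tau$. Lemma~\ref{lem:translate} applies with $I(W,W')=\deg W\deg W'$. It shows that $O(p\eps^{-4})$ orbits have $p/8$ or more lines on members of $\cW$.

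Every other orbit indexed by $\mathcal B$ contains at least $p/8$ of the $O(p^2\eps^{-4})$ biased lines not assigned to $\cW$. Hence $|\mathcal B|\lesssim p\eps^{-4}$. \qed

\section{Proof of Theorem~\ref{thm:main} when $-1$ is not a square}\label{sec:nonsplit}

\paragraph{Stronger result.}
In this case we determine how often $Ef$ can be large. When $\|f\|_2=1$, the root mean square of $Ef$ is $1/p$.

\begin{theoremprime}
Suppose that $-1$ is not a square in $\F_p$ and that $\|f\|_2=1$. Then, for every $\lambda>0$,
\[
  \#\{|Ef|\ge\lambda/p\}\lesssim p^3\lambda^{-4}+p^2\lambda^{-2}.
\]
\end{theoremprime}

Put $U=p\,Ef$. Since $|U|\le p$, this theorem gives
\[
  \sum|U|^3\lesssim p^3+\int_1^p(p^3\lambda^{-2}+p^2)\,d\lambda\lesssim p^3,
\]
which is the remaining case of Theorem~\ref{thm:main}.

Two ranges of $\lambda$ are easy. For bounded $\lambda$ there is nothing to prove. For $\lambda^2\ge2p$ we use the Stein--Tomas argument. The functions $\xi\mapsto e(x\cdot\xi+t\,\xi\cdot\xi)$ have norm $1$, and by the evaluation of Gauss sums their pairwise inner products are at most $1/p$ in absolute value. So the sum of $|Ef|^2$ over any $N$ points is at most $1+N/p$, which implies $\#\{|U|\ge\lambda\}\le2p^2\lambda^{-2}$. We assume henceforth that
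\[
  \lambda=6\theta,\qquad C_0\le\theta,\qquad\theta^2\le p/18,
\]
where $C_0$ is a large constant, and we show that $\#\{|U|\ge\lambda\}\lesssim p^3\theta^{-4}$.

\paragraph{Proof outline.}
The paraboloid no longer contains rational lines, and the reduction to $TF$ is not available. Instead we realize the values of $U$ as intersection numbers of a divisor with the lines on the Hermitian surface. We then lift these lines to the threefold of tangent directions, where the Riemann--Roch theorem takes over the role of the dimension count. Lifting curves in this way goes back to Bogomolov's use of symmetric differentials \cite{bog}. The slope variable in \cite{lewko_st,mx} is a similar device. The facts from algebraic geometry that we use are standard, and can be found in \cite{hartshorne}.

\paragraph{Lines on the Hermitian surface.}
Identify $\F_p^2$ with $\F_{p^2}=\F_p(\sqrt{-1})$, and write $\bar\xi=\xi^p$. Then $\xi\cdot\xi=\xi\bar\xi$, and every linear form on $\F_p^2$ is $\xi\mapsto x\xi+\bar x\bar\xi$ for a unique $x\in\F_{p^2}$. After relabelling the points $x$,
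\[
  U(x,t)=\frac1p\sum_\xi f(\xi)\,e(x\xi+\bar x\bar\xi+t\xi\bar\xi),\qquad\text{and}\qquad\sum_x|U(x,t)|^2=p^2\quad\text{for each }t.
\]
For $z,t\in\F_p$ and $x\in\F_{p^2}$ we set
\[
  v=v(z,x,t)=\begin{pmatrix}z&x\\\bar x&t\end{pmatrix},\qquad g(v)=\re\bigl(e(z)U(x,t)\bigr).
\]
Thus $g$ is a function on the $p^4$ Hermitian matrices, with $\E g=0$ and $\E g^2=\frac12$.

Let $S\subset\PP^3$ be the surface
\[
  \sigma_0^pw_0+\sigma_1^pw_1=\sigma_0w_0^p+\sigma_1w_1^p .
\]
It is smooth of degree $d=p+1$. If $H$ denotes the class of a plane section, then $H^2=d$ and $K_S=(d-4)H$. For each Hermitian $v$, the surface contains the line $\ell_v=\{w=v\sigma\}$. By adjunction, $\ell_v^2=1-p$. Two distinct lines $\ell_v,\ell_{v'}$ meet if and only if $\det(v-v')=0$. The automorphism $\tau\colon w_0\mapsto w_0+\sigma_0$ of $S$ has order $p$, and it takes $\ell_{v(z,x,t)}$ to $\ell_{v(z+1,x,t)}$.

\begin{lemma}\label{lem:gamma}
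The real divisor $\Gamma=-p^{-2}\sum_vg(v)\ell_v$ satisfies $\Gamma\cdot H=0$, $\Gamma^2=-p^2/2$, and $\Gamma\cdot\ell_v=g(v)$ for all $v$.
\end{lemma}
\begin{proof}
The function $g$ is a linear combination of the characters $\chi_\xi(v)=e(z+x\xi+\bar x\bar\xi+t\xi\bar\xi)$ and their conjugates. The entries of the symmetric matrix $(\ell_v\cdot\ell_{v'})$ depend only on $v-v'$, so these characters are eigenvectors. The eigenvalue is $1-p+\sum\chi_\xi(v)$, the sum being over the $v$ of rank one.

Fix representatives $\zeta=(\zeta_0,\zeta_1)^{\mathsf T}$ for the $p^2+1$ points of $\PP^1(\F_{p^2})$. Each $v$ of rank one is uniquely of the form $c\,\bar\zeta\zeta^{\mathsf T}$ with $c\in\F_p\setminus\{0\}$, and then $\chi_\xi(v)=e\bigl(c(\zeta_0+\zeta_1\xi)^{p+1}\bigr)$. The sum over $c$ is $p-1$ for one $\zeta$, and $-1$ for the others. So the eigenvalue is $-p^2$. This gives $\Gamma\cdot\ell_v=g(v)$, and hence $\Gamma^2=-p^{-2}\sum g^2=-p^2/2$. Finally, $\Gamma\cdot H=-p^{-2}\sum g=0$.
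\end{proof}

\paragraph{The threefold of tangent directions.}
Let $\cE=\Omega^1_S(2)$. It is globally generated, being a quotient of $\Omega^1_{\PP^3}(2)$, and $c_1(\cE)=dH$. Let $\pi\colon X\to S$ be the bundle of rank-one quotients of $\cE$. A point of $X$ is a point of $S$ together with a tangent direction. Let $A$ be the tautological class, so that $\pi_*\cO(nA)=\Sym^n\cE$. We also write $H$ for $\pi^*H$. Both $A$ and $H$ are nef, and both are preserved by the lift of $\tau$ to $X$. For divisors $B,B'$ on $S$ we have
\begin{equation}\label{eq:numbers}
  A^2\cdot\pi^*B=d\,H\cdot B,\qquad A\cdot\pi^*B\cdot\pi^*B'=B\cdot B',\qquad K_X=-2A+(2p-2)H .
\end{equation}

Every divisor $W$ on $X$ has class $aA+\pi^*B$ for some $a$ and $B$. Define
\[
  a(W)=a,\qquad b(W)=W\cdot A\cdot H=ad^2+B\cdot H .
\]
These are additive, invariant under $\tau$, and non-negative on effective divisors. For effective $W,W'$ it follows from \eqref{eq:numbers} that
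\begin{equation}\label{eq:bezout}
  W\cdot W'\cdot H=a(W)b(W')+a(W')b(W)-d^2a(W)a(W')\le a(W)b(W')+a(W')b(W).
\end{equation}
A prime divisor is \emph{horizontal} if it dominates $S$, in which case $a(W)\ge1$. Otherwise it is the preimage of a curve, and we call it \emph{vertical}.

The tangent directions of $\ell_v$ form a curve $\tl_v\subset X$. It corresponds to the quotient in the sequence
\[
  0\to N^*_{\ell_v/S}(2)\cong\cO(p+1)\to\cE|_{\ell_v}\to\Omega^1_{\ell_v}(2)\cong\cO\to0 .
\]
Hence $A\cdot\tl_v=0$ and $H\cdot\tl_v=1$, and the self-intersection of $\tl_v$ in the surface $\pi^{-1}(\ell_v)$ is $-(p+1)$. Since $H$ is nef, two effective divisors $W,W'$ without a common component share at most $W\cdot W'\cdot H$ of the curves $\tl_v$.

The next lemma replaces the construction of the polynomial $P$.

\begin{lemma}\label{lem:exist}
There is an effective $\Q$-divisor $D$ on $X$ such that $a(D)=1$, $b(D)\le2d^2$, and $D\cdot\tl_v\le-\theta^2$ whenever $g(v)\ge3\theta$.
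\end{lemma}
\begin{proof}
Let $G_0=\theta^2H-\theta\Gamma$. By \eqref{eq:numbers}, Lemma~\ref{lem:gamma} and $A^3\ge0$,
\[
  (A+\pi^*G_0)^3=A^3+3d\,H\cdot G_0+3G_0^2=A^3+3\theta^2d^2+3\theta^4d-\tfrac32\theta^2p^2>0 .
\]
Also $G_0\cdot H=\theta^2d$, and $G_0\cdot\ell_v\le-2\theta^2$ when $g(v)\ge3\theta$. Perturb the coefficients of $G_0$ to obtain a $\Q$-divisor $G$ such that
\[
  (A+\pi^*G)^3>0,\qquad0<G\cdot H<d^2,\qquad G\cdot\ell_v\le-\theta^2\quad\text{when }g(v)\ge3\theta .
\]
Put $L=A+\pi^*G$, and let $n$ be large and such that $nG$ is integral. By Riemann--Roch,
\[
  \chi(X,nL)=\tfrac16L^3n^3+O_{p,G}(n^2)>0 .
\]
We have $H^i(X,nL)=H^i(S,(\Sym^n\cE)(nG))$. For $i=2$ this space is dual to $\Hom(\Sym^n\cE,\cO(K_S-nG))$. The line bundle $\cO(K_S-nG)$ has no sections because $(K_S-nG)\cdot H<0$. As $\Sym^n\cE$ is globally generated, $H^2$ vanishes. Thus $h^0(X,nL)\ge\chi(X,nL)>0$, and we take $D$ to be $1/n$ times a member of $|nL|$.
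\end{proof}

\paragraph{Multiplicities along the lifted lines.}
The following three lemmas are the analogues of Lemma~\ref{lem:excess}(a), Lemma~\ref{lem:light} and Lemma~\ref{lem:excess}(b).

\begin{lemma}\label{lem:excess2}
Every effective $\Q$-divisor $W$ satisfies $W\cdot\tl_v\ge-d\,\mult(W,\tl_v)$.
\end{lemma}
\begin{proof}
We may assume that $W$ is integral. Put $m=\mult(W,\tl_v)$. The conormal bundle $N^*$ of $\tl_v$ in $X$ is an extension of two line bundles. One is the pullback of $N^*_{\ell_v/S}$, of degree $p-1$. The other is the conormal bundle of $\tl_v$ in $\pi^{-1}(\ell_v)$, of degree $p+1$. So $\Sym^mN^*$ has a filtration whose quotients are line bundles of degree at most $md$. The leading term of the equation of $W$ is a non-zero section of $\Sym^mN^*\otimes\cO(W)$ on $\tl_v$. Hence $md+W\cdot\tl_v\ge0$.
\end{proof}

\begin{lemma}\label{lem:light2}
Let $0<\kappa\le1$, and let $D_0$ be an effective $\Q$-divisor with $a(D_0)\le1$ and $b(D_0)\le2d^2$. Suppose that all its components are horizontal and have coefficients at most $\kappa$. Then the number of $v$ with $\mult(D_0,\tl_v)\ge2\kappa$ is $O(p^2\kappa^{-2})$.
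\end{lemma}
\begin{proof}
Let $\Lambda\subset\PP^3$ be a general plane, and let $Y=\pi^{-1}(S\cap\Lambda)$. This is a smooth ruled surface, and it meets the curves $\tl_v$ in distinct points $y_v$.

We first check that each component $W$ of $D_0$ restricts to a reduced curve on $Y$. At a smooth point of $W$ the differential of $\pi|_W$ is non-zero, because the fibres of $\pi$ are smooth curves. So the planes for which $Y$ is tangent to $W$ at that point form at most a pencil. Since $W$ has dimension $2$ and planes form a family of dimension $3$, a general $Y$ is tangent to $W$ at only finitely many smooth points. A general $Y$ also contains no curve of the singular locus of $W$, and no curve common to two components of $D_0$. Therefore $D_0|_Y=\sum\mu_jC_j$ with distinct irreducible curves $C_j$ and with $\mu_j\le\kappa$.

By \eqref{eq:numbers}, $K_Y=-2A+(2p-1)H$. Let $C\subset Y$ be an irreducible curve that is not a fibre, so that $C\cdot H\ge1$ and $C\cdot A\ge0$. The genus formula gives
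\[
  \sum_y\mult(C,y)\bigl(\mult(C,y)-1\bigr)\le C^2+C\cdot K_Y+2\le C^2+(2p+1)\,C\cdot H .
\]
For a fibre, the first and last expressions are both zero. For distinct curves we have $\sum_y\mult(C,y)\mult(C',y)\le C\cdot C'$. Put $m_v=\mult(D_0|_Y,y_v)$, which is at least $\mult(D_0,\tl_v)$. Expanding as in Lemma~\ref{lem:light}, and using \eqref{eq:bezout}, we obtain
\[
  \sum_{v:\ m_v\ge2\kappa}m_v(m_v-\kappa)\le D_0^2\cdot H+\kappa(2p+1)\,D_0\cdot H^2\le4d^2+(2p+1)d .
\]
Each term on the left is at least $2\kappa^2$.
\end{proof}

\begin{lemma}\label{lem:invariant}
Let $W$ be a horizontal prime divisor with $\tau W=W$ and $b(W)<p^3$. Then all matrices $v(z,x,t)$ with $W\cdot\tl_v<0$ have the same $t$.
\end{lemma}
\begin{proof}
Let $W$ have class $aA+\pi^*B$, so that $W\cdot\tl_v=B\cdot\ell_v$. Since $\tau W=W$, this number does not depend on $z$. On the plane $w_1=\bar x\sigma_0+t\sigma_1$, the equation of $S$ factors as
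\[
  \sigma_0\prod_{z\in\F_p}(w_0-z\sigma_0-x\sigma_1)=0 .
\]
So $\sum_z\ell_{v(z,x,t)}+\ell_t^\infty$ is a plane section, where $\ell_t^\infty=\{\sigma_0=0,\ w_1=t\sigma_1\}$. It follows that $p\,W\cdot\tl_v=B\cdot(H-\ell_t^\infty)$, which depends only on $t$.

Suppose that this number is negative for some $t$. Then $W$ contains all $p^3$ curves $\tl_{v(z,x,t)}$ with this $t$. Let $\phi=w_1-t\sigma_1$. The section $\sigma_0\,\mathrm d\phi-\phi\,\mathrm d\sigma_0$ of $\cE$ defines a divisor $Z_t$ of class $A$, consisting of the tangent directions that it annihilates. On $\ell_{v(z,x,t)}$ we have $\phi=\bar x\sigma_0$, so $Z_t$ contains the same $p^3$ curves. As $W\cdot Z_t\cdot H=b(W)<p^3$, the divisor $W$ must be a component of $Z_t$.

On the chart $\sigma_0=1$, the surface is $w_0^p-w_0=\sigma_1^pw_1-\sigma_1w_1^p$, and so $\mathrm d\sigma_1,\mathrm dw_1$ is a basis of the cotangent space at every point. There $Z_t$ is defined by the form $\mathrm dw_1-t\,\mathrm d\sigma_1$. Hence the divisors $Z_t$ are disjoint over this chart, and the horizontal divisor $W$ lies in at most one of them.
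\end{proof}

\paragraph{Proof of Theorem 1$'$.}
Let $D$ be as in Lemma~\ref{lem:exist}, and put $\kappa=\theta^2/(4d)\le1$. Write $D=\pi^*B+D_0+D_1$. Here $\pi^*B$ is the vertical part, $D_0$ collects the horizontal components with coefficient at most $\kappa$, and $D_1$ collects the other horizontal components, which we call \emph{heavy}. Summing over the heavy components, we have
\begin{equation}\label{eq:heavy}
  \sum a(W)\le\frac1\kappa=\frac{4d}{\theta^2},\qquad\sum b(W)\le\frac{2d^2}{\kappa}=\frac{8d^3}{\theta^2}.
\end{equation}
Since $\theta\ge C_0$, there are at most $p/16$ heavy components, and each has $b(W)<p^3$.

If $g(v)\ge3\theta$, then $D\cdot\tl_v\le-\theta^2$, and so one of the following holds.
\begin{enumerate}
\item[(i)] $B\cdot\ell_v\le-\theta^2/4$. As $B$ is effective and $\ell_v^2=1-p$, the coefficient of $\ell_v$ in $B$ is then at least $\kappa$. Because $B\cdot H\le2d^2$, this happens for at most $2d^2/\kappa$ matrices $v$.
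\item[(ii)] $D_0\cdot\tl_v\le-\theta^2/2$. Then $\mult(D_0,\tl_v)\ge2\kappa$ by Lemma~\ref{lem:excess2}. By Lemma~\ref{lem:light2}, this happens for $O(p^2\kappa^{-2})$ matrices $v$.
\item[(iii)] $W\cdot\tl_v<0$ for a heavy component $W$ fixed by $\tau$.
\item[(iv)] $W\cdot\tl_v<0$ for a heavy component $W$ not fixed by $\tau$. Then $\tl_v\subset W$.
\end{enumerate}

Now consider the pairs $(x,t)$ with $|U(x,t)|\ge\lambda=6\theta$. For each of them, at least $p/4$ values of $z$ satisfy $g(v(z,x,t))\ge3\theta$. Hence one of three things is true of the pair.

First, some $z$ may fall under (iii). By Lemma~\ref{lem:invariant} and \eqref{eq:heavy}, this is possible for at most $1/\kappa$ values of $t$. Since $\sum_x|U(x,t)|^2=p^2$, each $t$ accounts for at most $p^2\lambda^{-2}$ pairs. So there are $O(p^3\theta^{-4})$ such pairs.

Second, at least $p/8$ values of $z$ may fall under (i) or (ii). These two cases involve $O(p^2\kappa^{-2})=O(p^4\theta^{-4})$ matrices in all, so again there are $O(p^3\theta^{-4})$ such pairs.

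Third, at least $p/8$ values of $z$ may fall under (iv). We apply Lemma~\ref{lem:translate} to the curves $\tl_v$ and to the heavy components not fixed by $\tau$. By \eqref{eq:bezout} we may take $I(W,W')=a(W)b(W')+a(W')b(W)$. By \eqref{eq:heavy}, the number of such pairs is at most
\[
  \frac{128}{p}\cdot\frac{4d^2}{\kappa^2}\lesssim p^3\theta^{-4}.
\]
This completes the proof of Theorem 1$'$, and with it that of Theorem~\ref{thm:main}. \qed

\section{Sharpness and other fields}\label{sec:problems}

Both terms in Theorem 1$'$ are needed. Let $f$ be the normalized indicator function of $\{1,\dots,N\}^2$, where $N\le\sqrt p$. Then $p|Ef|\gtrsim N$ whenever $|x_1|,|x_2|\le cp/N$ and $|t|\le cp/N^2$, for a small constant $c$. This gives $\gtrsim p^3N^{-4}$ points. If instead $f$ is a normalized sum of $N$ distinct characters, then $p|Ef|=pN^{-1/2}$ at $N$ points with $t=0$. So the theorem is sharp, up to constants, for all $1\le\lambda\le p$.

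The use of primality in Lemma~\ref{lem:translate} cannot be avoided, for Theorem 1$'$ is false over general finite fields. Take $q=p^3$, compose $e$ with the trace, and let $f$ be the normalized indicator function of $\F_p^2\subset\F_q^2$. Then $q\,Ef=p$ at the $p^6$ points whose coordinates have trace zero, whereas the analogue of Theorem 1$'$ would allow only $O(p^5)$ such points. This example is consistent with the $\ell^3$ estimate. Our argument does not settle the conjecture for fields of non-prime order, where one would have to understand the heavy components that are fixed by a large proper subgroup of the translations. Nor does it settle the conjecture in dimensions above three.

\end{document}
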